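\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pr}{pr}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}

\title{Optimal estimates for the arithmetic Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n,d\ge2$. We show that any family of integer polynomials in $n$ variables, of degree at most $d$ and height at most $h$, without common complex zeros, satisfies a B\'ezout identity over $\Z$ of degree at most $d^n$ and height at most $(n+1)d^n\big(h+10\log\binom{n+d}{n}\big)$. The degree bound is Koll\'ar's and cannot be lowered. The height bound is optimal except for the value of the constant $10$, even if arbitrary degrees are allowed. This improves the estimates of Krick--Pardo--Sombra and D'Andrea--Krick--Sombra.

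The proof constructs a B\'ezout identity that is canonical modulo Koszul relations, and estimates it at each place in coordinates adapted to that place.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Over the integers, Hilbert's Nullstellensatz takes the following form:
\begin{quote}\em
If $f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ have no common zero in $\C^n$, then some non-zero integer $a$ can be written as $g_1f_1+\dots+g_sf_s$ with $g_i\in\Z[x_1,\dots,x_n]$.
\end{quote}
An arithmetic Nullstellensatz bounds the degree and the height of such a B\'ezout identity. By the \emph{height} $h(f)$ we mean the logarithm of the largest absolute value of a coefficient of $f$. Throughout the paper
\[
n\ge2,\qquad d\ge2,\qquad N:=\binom{n+d}{n}.
\]
The cases $n=1$ and $d=1$ are settled by Cramer's rule. Our main result is the following.

\begin{mainthm}\label{T1}
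Suppose that $f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ have degree at most $d$ and no common zero in $\C^n$, and put $h:=\max_ih(f_i)$. Then one can find $a\in\Z\setminus\{0\}$ and $g_1,\dots,g_s\in\Z[x_1,\dots,x_n]$ with
\begin{itemize}
\item $a=g_1f_1+\dots+g_sf_s$,
\item $\deg(g_if_i)\le d^n$,
\item $h(a),\,h(g_i)\le(n+1)\,d^n\,(h+10\log N)$.
\end{itemize}
\end{mainthm}

The bounds do not depend on $s$. If $L$ is the sum of the absolute values of all the coefficients of all the $f_i$, the proof also gives the height bound
\[
(n+1)\,d^n\,\big(\log L+6\log(5d)\big).\tag{$*$}
\]

The degree bound is attained by the classical example of Masser--Philippon type \cite{Bro,Kol}
\[
x_1^d,\quad x_1x_n^{d-1}-x_2^d,\quad\dots,\quad x_{n-2}x_n^{d-1}-x_{n-1}^d,\quad x_{n-1}x_n^{d-1}-1.
\]
Indeed, substituting $x_n=1/t$ and $x_k=t^{d^{n-k}-1}$ for $k<n$ in a B\'ezout identity shows that $\deg g_1\ge d^n-d$.

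For the height we prove a matching lower bound. Let $\mu(n,d)$ be the maximum of $|\Res(P_0,\dots,P_n)|$ over all forms $P_i$ of degree $d$ in $n+1$ variables with real coefficients in $[-1,1]$.

\begin{mainthm}\label{T2}\leavevmode
\begin{enumerate}
\item For every $\varepsilon>0$ there are systems as in Theorem \ref{T1}, with $s=n+1$ and $h$ arbitrarily large, for which every B\'ezout identity, of any degree, has
$h(a)\ge(n+1)d^nh+\log\mu(n,d)-\varepsilon$.
\item If $s\le n+1$ and $h$ is large enough in terms of $n$ and $d$, then Theorem \ref{T1} holds with the height bound $(n+1)d^nh+\log\mu(n,d)$.
\item We have $\log\mu(n,d)\ge(n+1)\,d^n\,\big(\frac14\log N-2\big)$.
\end{enumerate}
\end{mainthm}

Thus the coefficient of $h$ in Theorem \ref{T1} is exact, and $10$ cannot be replaced by a constant below $1/4$. For $n+1$ polynomials of large height, even the additive term is identified exactly. We do not determine the best absolute constant in front of $\log N$.

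\medskip

We first recall what is known about degrees alone. Brownawell \cite{Bro} replaced Hermann's doubly exponential bound by a singly exponential one, and Koll\'ar \cite{Kol} proved that $\deg(g_if_i)\le\max\{3,d\}^n$ can be achieved. For $d=2$, bounds within a factor $2$ of $d^n$ are due to Sombra \cite{Som} and Jelonek \cite{Jel}. The bound $d^n$ for this case follows from recent work of Li, Meng, Su and Zhu \cite{LMSZ}. So the degree bound of Theorem \ref{T1}, taken by itself, is not new.

Turning to heights, Philippon \cite{Phi91} estimated the integer $a$. Berenstein and Yger \cite{BY91,BY99} and Krick and Pardo \cite{KP} estimated the $g_i$ as well. Krick, Pardo and Sombra \cite[Theorem 1]{KPS} then obtained
\[
\deg g_i\le4nd^n,\qquad h(a),h(g_i)\le4n(n+1)d^n\big(h+\log s+(n+7)\log(n+1)\,d\big).
\]
D'Andrea, Krick and Sombra \cite[Theorem 1]{DKS} made Jelonek's method arithmetic. For $s\le n+1$ their result gives
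\[
\deg(g_if_i)\le d^s,\qquad h(a),h(g_i)\le s\,d^{s-1}h+(4n+8)\log(n+3)\,d^s.
\]
They also treat more polynomials, with larger constants. In addition they allow an ambient variety and individual degrees and heights, which we do not consider. For $s\le n$ their estimate remains the one to use.

For $s>n$, the first of these two results loses a factor $4n$ both in the degree and in the coefficient of $h$. The second has the right coefficient of $h$, but loses a factor $d$ in the degree. Both height bounds contain a term of order at least $d^{n+1}$. Theorem \ref{T1} removes all these losses at once; note that $\log N\le\min\{n\log(d+1),\,d\log(n+1)\}$.

\medskip

The main idea of the proof is to work modulo the Koszul relations $f_i\cdot f_k-f_k\cdot f_i=0$. In any sufficiently general coordinates we write down a B\'ezout identity of degree $d^n$ by iterated Laurent expansions. We show that its class modulo Koszul relations does not depend on the coordinates. Hence this class can be estimated at each place in the coordinates best suited to that place. Since the Koszul relations have small coefficients, a rounding argument then yields a small integral representative.

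Several ingredients come from earlier work. The Laurent expansions are an algebraic form of the Coleff--Herrera residues \cite{CH}, and Andersson \cite{And} combined residue currents with the Koszul complex to solve division problems. Division by means of norms and adjoint polynomials, and linear combinations with roots of unity as coefficients, are taken from \cite{KPS}. The bookkeeping of components at infinity is Koll\'ar's \cite{Kol}. The purity argument in Lemma \ref{tau} is a concrete version of the one used in \cite{LMSZ} to bound degrees.

\medskip

Section 1 collects facts on Chow forms and prepares the equations. Section 2 constructs the canonical identity, and Section 3 estimates it at each place. Theorems \ref{T1} and \ref{T2} are proved in Section 4.

\section{Height of polynomials and cycles}

We put $D:=d^n$. Since $n,d\ge2$, we have
\begin{equation}\label{elem}
\begin{gathered}
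(n+1)(d-1)+1\le D,\qquad nd\le D,\qquad \max\{d-1,n-1\}\le D/4,\\
\sum_{j=1}^nd^j\le2D,\qquad\sum_{j=1}^n(n+1-j)d^j\le4D,\qquad\sum_{j=1}^{n-1}(n+1-j)d^{j+1}\le6D.
\end{gathered}
\end{equation}

\subsection{Norms of polynomials}

For a polynomial $p=\sum p_\alpha x^\alpha$ over a valued field, we write $|p|:=\max|p_\alpha|$. Over $\overline\Q_p$ this norm is multiplicative and equals the maximum of $p$ at integral points. Over $\C$ we also use the submultiplicative norms
\[
\|p\|_1:=\sum|p_\alpha|,\qquad\|p\|_{(r)}:=\sum|p_\alpha|\,r^{|\alpha|}.
\]
For vectors and linear forms, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ have their usual meaning.

The Mahler measure $m(p)$ is the mean of $\log|p|$ on the unit torus. It is additive, and $m(u)\ge\log\|u\|_\infty$ for a linear form $u$. We call $p$ \emph{monic} if its leading coefficient for a fixed lexicographic order is $1$. In that case $m(p)\ge0$ and $|p|\ge1$. If $\Phi$ is homogeneous of degree $\delta$ in each of several groups of variables $u_k$, then
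\begin{equation}\label{mahler}
|\Phi(u)|\le e^{m(\Phi)}\prod_k\|u_k\|_1^{\delta}.
\end{equation}
This follows from Mahler's bound for the coefficients by binomial numbers, applied one variable at a time (compare \cite[Lemme 1.13]{Phi86}).

For the properties of the multivariate resultant we refer to \cite{Jou}. The next inequality is known; the proof is the Gershgorin argument of \cite{Qi}.

\begin{lem}\label{res}
Complex forms $P_0,\dots,P_n$ of degrees $k_0,\dots,k_n\ge1$ in $x_0,\dots,x_n$ satisfy $|\Res(P_0,\dots,P_n)|\le\prod_i\|P_i\|_1^{k_0\cdots k_n/k_i}$.
\end{lem}

\begin{proof}
By homogeneity we may assume $\|P_i\|_1=1$. The polynomial $\Res(Yx_0^{k_0}-P_0,\dots,Yx_n^{k_n}-P_n)$ is monic in $Y$. If $Y$ is a root, take a common zero $\xi$ with $\|\xi\|_\infty=|\xi_i|=1$. Then $|Y|=|P_i(\xi)|\le1$. So the constant term has modulus at most $1$.
\end{proof}

\subsection{Chow forms and characteristic polynomials}\label{chow}

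Let $k$ be a field of characteristic zero and $R:=k[x_0,\dots,x_n]$. Let $V$ be an effective cycle of $\PP^n_k$ of dimension $\ell$ and degree $\delta$. Let $\Phi(u_0,\dots,u_\ell)$ be a Chow form of $V$; its arguments are linear forms. We use the following standard facts, for which see \cite{Phi86}, \cite[Sections 1 and 2]{KPS} and \cite[Section 1]{DKS}.

\begin{itemize}
\item $\Phi$ has degree $\delta$ in each argument, and is unchanged when a multiple of one argument is added to another. It vanishes exactly when the arguments have a common zero on $V$. Sums of cycles correspond to products of Chow forms. The Chow forms of the zero cycle are the non-zero constants.

\item Let $V$ be the cycle of a homogeneous ideal $I$, and suppose $\Phi(u_0,\dots,u_\ell)\ne0$. Then $R/I$ is a finite module of rank $\delta$ over $A:=k[u_0,\dots,u_\ell]$. Each $b\in\overline k^{\,\ell+1}$ has a \emph{fibre} $V(b)$. This is a list, with repetitions, of $\delta$ points $\xi$ of the affine cone over $V$ with $u(\xi)=b$. The characteristic polynomial of $p\in R$ has coefficients in $A$, and specializes at $b$ to $\prod_{\xi\in V(b)}(T-p(\xi))$.

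\item For $b$ in a dense open set, the multiplicities in $V(b)$ are the local lengths of the quotient by $I+(u-b)$. Hence
\begin{equation}\label{prodm}
\prod_{\xi\in V(b)}\fm_\xi\subset I+(u_0-b_0,\dots,u_\ell-b_\ell),
\end{equation}
where $\fm_\xi$ is the maximal ideal of $\xi$. If $\ell=0$, this holds for every $b\ne0$ by homogeneity.

\item (Poisson formula.) Let $F$ be a form of degree $d$ vanishing on no component of $V$. Let $\Psi$ be a Chow form of $V\cdot F$, with $\Psi:=1$ if $\ell=0$. Then there is $c\in k^*$, independent of $u$, such that
\begin{equation}\label{poisson}
\Phi(u_0,\dots,u_\ell)^d\prod_{\xi\in V(1,0,\dots,0)}F(\xi)=c\,\Psi(u_1,\dots,u_\ell).
\end{equation}
\end{itemize}

When $\ell=0$ and $k=\C$, we write $\Phi(u)=c_0\prod_iu(z_i)$ and put
\[
H(\Phi):=|c_0|\prod_i\|z_i\|_\infty.
\]
This quantity is multiplicative, is at least $1$ if $\Phi$ is monic, and satisfies $\log H(\Phi)\le m(\Phi)$.

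\subsection{Equations in general position}\label{general}

Fix $f_1,\dots,f_s$ as in Theorem \ref{T1}, and put $L:=\sum_i\|f_i\|_1$ and $\Lambda:=L+1$. For $j=1,\dots,n+1$ we choose successively a root of unity $\lambda_j$, of order a power of $2$, such that
\[
\phi_j:=\sum_{i=1}^s\lambda_j^{i-1}f_i
\]
vanishes identically on no component of the zero set of $\phi_1,\dots,\phi_{j-1}$ in $\C^n$. This is possible because the $f_i$ have no common zero, so that each component excludes only finitely many values of $\lambda_j$. All the $\lambda_j$ lie in a field $K=\Q(\zeta)$, where $\zeta$ is a root of unity of order $q$ and $q\ge4$ is a power of $2$.

Let $F_j:=x_0^d\phi_j(x/x_0)\in\cO_K[x_0,\dots,x_n]$. Then $\|F_j\|_1\le L$ in every complex embedding of $K$. Put $I_0:=0$ and
\[
J_j:=(I_{j-1},F_j),\qquad I_j:=J_j:x_0^\infty\qquad(1\le j\le n).
\]
The ideal $I_j$ is the homogenization of $(\phi_1,\dots,\phi_j)$. By Macaulay's unmixedness theorem, it is either the unit ideal or unmixed of height $j$, and $F_{j+1}$ is not a zero-divisor modulo $I_j$.

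Let $V_j$ be the cycle of $I_j$ and $\delta_j$ its degree. Let $W_j=V_{j-1}\cdot F_j$ be the cycle of $J_j$, and put $W_0:=V_0=\PP^n$. The cycle $W_j-V_j$ is effective and lies in $\{x_0=0\}$. Its degree is $e_j:=d\delta_{j-1}-\delta_j$. Put $E_j:=e_1+\dots+e_j$ and $E_0:=0$. Since $E_j+\delta_j=E_{j-1}+d\delta_{j-1}$, induction gives
\begin{equation}\label{bez}
e_j+\delta_j\le E_j+\delta_j\le d^j.
\end{equation}

\subsection{An arithmetic B\'ezout inequality}

The following proof uses a deformation in the manner of Canny \cite{Can}.

\begin{lem}\label{heights}
The cycles $V_1,\dots,V_n$ have Chow forms $\Phi_j(u_{j+1},\dots,u_{n+1})$ with coefficients in $\cO_K$ such that, in every complex embedding of $K$,
\begin{itemize}
\item $m(\Phi_j)\le jd^{j-1}\log\Lambda+(n+1-j)d^j\log(n+1)$,
\item $\log H(\Phi_n)\le nd^{n-1}\log\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Put $F_i^t:=F_i+tx_i^d$. The polynomial $\Res(F^t_1,\dots,F^t_j,u_{j+1},\dots,u_{n+1})$ is non-zero, as its leading coefficient in $t$ shows. It is a Chow form of the complete intersection defined by $F_1^t,\dots,F_j^t$ over $K(t)$. Its lowest non-zero coefficient in $t$, say $\widetilde\Phi_j$, is therefore a Chow form of the specialization of this cycle at $t=0$.

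Since $\phi_1,\dots,\phi_j$ cut out codimension $j$, the family is flat along $t=0$ in the chart $x_0\ne0$. So the specialization is $V_j$ plus an effective cycle at infinity. Thus $\widetilde\Phi_j=\Phi_j\Phi'_j$, with $\Phi_j$ a Chow form of $V_j$ and $\Phi_j'$ monic. By Gauss's lemma, $\Phi_j$ is integral.

Cauchy's inequality on $|t|=1$ and Lemma \ref{res} give
$|\widetilde\Phi_j(u)|\le\Lambda^{jd^{j-1}}\prod_k\|u_k\|_1^{d^j}$.
As $m(\Phi_j)\le m(\widetilde\Phi_j)$, the first estimate follows.

Now write $\widetilde\Phi_n(u)=c_0\prod_iu(z_i)$, and let $P$ be a form of degree $k$. By the Poisson formula, $\pm c_0^k\prod_iP(z_i)$ is a coefficient of $\Res(F_1^t,\dots,F_n^t,P)$ with respect to $t$. Its modulus is therefore at most $\Lambda^{knd^{n-1}}\|P\|_1^{D}$. Take $P=\sum_lv_lx_l^k$ and average the logarithm over $|v_l|=1$. This gives
\[
k\log H(\widetilde\Phi_n)\le knd^{n-1}\log\Lambda+D\log(n+1).
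\]
Let $k\to\infty$, and use $H(\Phi_n)\le H(\widetilde\Phi_n)$.
\end{proof}

We fix these $\Phi_j$ and put $\Phi_0:=\det$. For $1\le j\le n$, let $\Psi_j$ be the product of $\Phi_j$ and the monic Chow form of $W_j-V_j$. It is a Chow form of $W_j$. We have $m(\Psi_j)\ge m(\Phi_j)$ at the archimedean places, and $|\Psi_j|\ge|\Phi_j|$ at the others. Put $\Psi_{n+1}:=1$. For $0\le j\le n$, let $c_{j+1}\in K^*$ be the constant in \eqref{poisson} for $\Phi_j$, $F_{j+1}$ and $\Psi_{j+1}$. Finally set
\[
c:=c_1\cdots c_{n+1},\qquad\Psi:=\Psi_1\cdots\Psi_n.
\]
The number $c$ will serve as the denominator of our identity.

\section{A canonical B\'ezout identity}

In this section $k$ is any extension of $K$ and $R=k[x_0,\dots,x_n]$. A basis $y=(y_1,\dots,y_{n+1})$ of the linear forms is called \emph{admissible} if $\Psi(y)\ne0$. Here $\Phi_j(y)$ and $\Psi_j(y)$ denote the values at $(y_{j+1},\dots,y_{n+1})$. We fix an admissible basis and put $A_j:=k[y_{j+1},\dots,y_{n+1}]$.

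For $0\le j\le n$, the $A_j$-module $R/I_j$ is finite and torsion-free of rank $\delta_j$. Let $\sum_i(-1)^ia_iT^{\delta_j-i}$ be the characteristic polynomial of $F_{j+1}$ on it. We define the norm and the adjoint by
\[
\cN_j:=a_{\delta_j},\qquad F^*_{j+1}:=\sum_{i<\delta_j}a_i\,(-F_{j+1})^{\delta_j-1-i}.
\]
By the Cayley--Hamilton theorem, $F_{j+1}F_{j+1}^*\equiv\cN_j\pmod{I_j}$. The form $\cN_j\in A_j$ has degree $d\delta_j$. Let $\nu_j$ be its coefficient of $y_{j+1}^{d\delta_j}$. Formula \eqref{poisson} says that $\nu_j\Phi_j(y)^d=c_{j+1}\Psi_{j+1}(y)$. So $\nu_j\ne0$, and
\begin{equation}\label{key}
\frac{c}{\nu_0\cdots\nu_n}=\frac{\Phi_0(y)^d\cdots\Phi_n(y)^d}{\Psi(y)}.
\end{equation}
When $\delta_j=0$, these definitions give $\cN_j=\nu_j=1$ and $F_{j+1}^*=0$.

\subsection{A resolution by Laurent series}

For $0\le j\le n$, consider the formal, possibly infinite, linear combinations of Laurent monomials $y^\alpha$ of a fixed total degree with
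\[
\alpha_1,\dots,\alpha_j<0,\qquad\alpha_{j+1}\in\Z,\qquad\alpha_{j+2},\dots,\alpha_{n+1}\ge0.
\]
Let $T^j$ be the direct sum of these spaces over all degrees. It is a graded $R$-module: one multiplies, and then deletes the monomials in which some $\alpha_i$ with $i\le j$ is non-negative.

For $0\le j\le n+1$, define $\Omega^j$ in the same way by the conditions $\alpha_i<0$ for $i\le j$ and $\alpha_i\ge0$ for $i>j$. Then $\Omega^0=R$, and there are exact sequences of $R$-modules
\[
0\longrightarrow\Omega^j\longrightarrow T^j\stackrel{\partial}{\longrightarrow}\Omega^{j+1}\longrightarrow0,
\]
where $\partial$ keeps the terms with $\alpha_{j+1}<0$. They combine into a resolution $T^\bullet$ of $R$, with $T^{n+1}:=\Omega^{n+1}$. For $\omega\in\Omega^{j+1}$, we write $\widetilde\omega$ for the same series regarded as an element of $T^j$, so that $\partial\widetilde\omega=\omega$.

For $t\in T^j$ and $p\in R$, let $\langle t,p\rangle$ be the coefficient of $(y_1\cdots y_j)^{-1}$ in $pt$. It is $A_j$-linear in $p$, and
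\[
t=\sum_{\beta}\langle t,y^\beta\rangle\,y_1^{-\beta_1-1}\cdots y_j^{-\beta_j-1},\qquad y^\beta=y_1^{\beta_1}\cdots y_j^{\beta_j}.
\]
Moreover, $\langle\partial t,p\rangle$ is the coefficient of $y_{j+1}^{-1}$ in $\langle t,p\rangle$.

If $t\in\Omega^j$, the coefficients $\langle t,y^\beta\rangle$ lie in $A_j$. Hence $\Omega^j$ is torsion-free over $A_j$. In general they lie in the ring
\[
k[[y_{j+2}/y_{j+1},\dots,y_{n+1}/y_{j+1}]]\,[y_{j+1}^{\pm1}].
\]
This ring acts on $T^j$ and commutes with the action of $R$. The form $\cN_j$ is a unit in it, because $\nu_j\ne0$.

\subsection{Division modulo complete intersection ideals}

We define $\eta_j\in\Omega^j$ and $\tau_j\in T^j$, for $0\le j\le n$, by
\begin{equation}\label{rec}
\eta_0:=1,\qquad\tau_j:=\cN_j^{-1}F^*_{j+1}\,\eta_j,\qquad\eta_{j+1}:=x_0^{e_{j+1}}\,\partial\tau_j.
\end{equation}
The element $\eta_j$ is homogeneous of degree $E_j-jd$, and $\tau_j$ of degree $E_j-(j+1)d$.

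\begin{lem}\label{tau}
We have $I_j\eta_j=0$, $I_j\tau_j=0$ and $F_{j+1}\tau_j=\eta_j$.
\end{lem}

\begin{proof}
The first equality implies the other two, and it is trivial for $j=0$. Assume it for some $j<n$. Since $\partial\eta_j=0$, the ideal $J_{j+1}$ kills $\partial\tau_j$.

The finite $A_{j+1}$-module $I_{j+1}/J_{j+1}$ has rank $e_{j+1}$, and $x_0$ acts nilpotently on it. Thus $x_0^{e_{j+1}}$ maps it into its torsion submodule. As $\Omega^{j+1}$ is torsion-free over $A_{j+1}$, the ideal $x_0^{e_{j+1}}I_{j+1}$ kills $\partial\tau_j$.
\end{proof}

By \eqref{bez} we may put $t_j:=x_0^{D-E_j}\tau_j$, which has degree $D-(j+1)d$. Then
\begin{equation}\label{chain}
I_jt_j=0,\qquad F_1t_0=x_0^D,\qquad F_{j+1}t_j=\partial t_{j-1}\quad(1\le j\le n).
\end{equation}
Moreover $\partial t_n=0$. Indeed, $\Omega^{n+1}$ vanishes in degrees greater than $-n-1$, and $D-(n+1)d\ge-n$ by \eqref{elem}.

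Let $\cK_\bullet$ be the Koszul complex of $F_1,\dots,F_{n+1}$. It is the exterior algebra over $R$ on generators $\theta_1,\dots,\theta_{n+1}$ of degree $d$, with differential $\iota$ given by $\iota\theta_i=F_i$. Write $\theta_{[j]}:=\theta_j\wedge\dots\wedge\theta_1$. By descending induction we define $\omega_j\in\cK_{j+1}\otimes T^j$ through
\begin{equation}\label{omega}
\omega_n:=\theta_{[n+1]}\,t_n,\qquad\omega_j:=\theta_{[j+1]}\,t_j-\iota\widetilde\omega_{j+1}.
\end{equation}
Since $F_1,\dots,F_j$ kill $t_j$ and $\iota^2=0$, we have $\iota\omega_j=\theta_{[j]}F_{j+1}t_j$. We also have $\partial\omega_n=0$, and for $j<n$
\[
\partial\omega_j=\theta_{[j+1]}\,\partial t_j-\iota\omega_{j+1}=0
\]
by \eqref{chain}. So $\omega_j\in\cK_{j+1}\otimes\Omega^j$, and the definition of $\omega_{j-1}$ makes sense. In particular $G:=\omega_0=\sum_jG_j\theta_j$ has polynomial coefficients. These are forms of degree $D-d$ satisfying
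\[
x_0^D=G_1F_1+\dots+G_{n+1}F_{n+1}.
\]

\subsection{Independence of the coordinates}

\begin{prop}\label{indep}
If $G$ and $G'$ come from two admissible bases, then $G-G'=\iota w$ for some $w\in\cK_2$, homogeneous of degree $D$.
\end{prop}

\begin{proof}
Let $(\cE^\bullet,\partial)$ be the minimal injective resolution of $R$. All the associated primes of $\cE^j$ have height $j$ \cite[Theorem 18.8]{Mat}. No such prime contains $(I_j,F_{j+1})$, so this ideal kills no non-zero element of $\cE^j$.

Choose maps of complexes $\varphi:T^\bullet\to\cE^\bullet$ and $\varphi':T'^\bullet\to\cE^\bullet$ extending the identity of $R$. Then $\varphi t_j=\varphi't'_j$ for all $j$. Indeed, by \eqref{chain} and induction on $j$, the difference is killed by $I_j$ and by $F_{j+1}$.

Put $Z^j:=\ker(\cE^j\to\cE^{j+1})$. We claim that
\[
\varphi\omega_j-\varphi'\omega_j'\in\iota(\cK_{j+2}\otimes Z^j).
\]
For $j=n$ the difference is zero. Assume the claim for $j+1$, and put $v:=\varphi\widetilde\omega_{j+1}-\varphi'\widetilde\omega'_{j+1}$. As $Z^{j+1}=\partial\cE^j$, we have $\partial v=\iota\partial v'$ for some $v'\in\cK_{j+3}\otimes\cE^j$. Then $v-\iota v'$ lies in $\cK_{j+2}\otimes Z^j$, and \eqref{omega} gives
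\[
\varphi\omega_j-\varphi'\omega'_j=-\iota v=-\iota(v-\iota v').
\]
This proves the claim. For $j=0$ it says that $G-G'\in\iota\cK_2$, and we take the component of degree $D$.
\end{proof}

\section{Local estimates}

\subsection{Non-archimedean places}

\begin{prop}\label{finite}
For every embedding of $K$ into $k=\overline\Q_p$, there is an admissible basis for which $cG$ has integral coefficients.
\end{prop}

\begin{proof}
The residue field is infinite. So we can choose $y$ with integral coefficients, $|\det y|=1$, and $|\Psi_j(y)|=|\Psi_j|$ for all $j$.

Every point $\xi$ of the cone over $W_j$ then satisfies
\begin{equation}\label{padic}
\max_i|\xi_i|\le\max_{l>j}|y_l(\xi)|.
\end{equation}
For $j=0$ this holds because $|\det y|=1$. If it failed for some $j\ge1$, scale $\xi$ to be integral with $\xi_i=1$ for some $i$. The forms $y_l-y_l(\xi)x_i$, for $l>j$, would be congruent to the $y_l$ modulo the maximal ideal, and $\Psi_j$ would vanish at them. This contradicts $|\Psi_j(y)|=|\Psi_j|$.

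By \eqref{padic}, the fibres $V_j(b)$ over integral points $b$ are integral. Hence $F_{j+1}^*$ and $\cN_j$ have integral coefficients, and $|\nu_j|\le1$.

Let $j<n$, and give integral values to $y_{j+2},\dots,y_{n+1}$. Each root of $\cN_j$ in the variable $y_{j+1}$ comes from a point of the cone over $W_{j+1}$, so it is integral by \eqref{padic}. Therefore $\cN_j/\nu_j$ has integral coefficients, and so does the series $\nu_j\cN_j^{-1}$. For $j=n$ this is trivial.

It now follows from \eqref{rec} that $\nu_0\cdots\nu_j\tau_j$ is integral, and from \eqref{omega} that $\nu_0\cdots\nu_nG$ is integral. Finally, \eqref{key} gives
\[
\Big|\frac c{\nu_0\cdots\nu_n}\Big|\le\prod_{j=1}^n\frac{|\Phi_j|^d}{|\Psi_j|}\le\prod_{j=1}^n|\Phi_j|^{d-1}\le1.\qedhere
\]
\end{proof}

\subsection{Archimedean places}

We fix an embedding of $K$ into $k=\C$ and put
\[
\rho:=2d^{n/2},\qquad r:=2\rho,\qquad C:=3\,r^{11}(n+1)^{25/2}.
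\]

\begin{prop}\label{infinite}
There is an admissible basis for which
\[
\sum_j|cG_j|\le\Lambda^{nD+\delta_n-1}\,C^D.
\]
\end{prop}

We need three lemmas. The first one provides the basis.

\begin{lem}\label{frame}
There is an orthonormal admissible basis $y$ such that
\begin{itemize}
\item $\|\xi\|_2\le\rho\max_{l>j}|y_l(\xi)|$ for $0\le j\le n$ and all $\xi$ in the cone over $W_j$,
\item $\log|\Psi(y)|\ge\sum_{j=1}^n\big(m(\Phi_j)-\frac12(n+1-j)d^j\log(n+1)\big)$.
\end{itemize}
\end{lem}

\begin{proof}
The polynomial $\Psi(u_2,\dots,u_{n+1})$ is homogeneous of some degree $\Delta_l>0$ in $u_l$. By \eqref{bez} and \eqref{elem},
\[
\sum_l\Delta_l\le\sum_{j=1}^n(n+1-j)d^j\le\rho^2.
\]
Let $y_2,\dots,y_{n+1}$ maximize $|\Psi|$ on the product of the unit spheres. Then
\begin{equation}\label{max}
|\Psi(u)|\le|\Psi(y)|\prod_l\|u_l\|_2^{\Delta_l}\quad\text{for all }u.
\end{equation}
Subtracting from $y_l$ a combination of $y_{l+1},\dots,y_{n+1}$ does not change $\Psi(y)$. By \eqref{max}, it cannot shorten $y_l$. So the $y_l$ are orthonormal, and we complete them with $y_1$. The second assertion follows by averaging the logarithm of \eqref{max} over the unit torus.

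The first assertion is clear for $j=0$. Let $j\ge1$ and $\|\xi\|_2=1$, and let $\xi^*$ be the linear form $\sum_i\overline{\xi_i}x_i$. For $z\in\C$, put
\[
u_l(z):=y_l+(z-1)\,y_l(\xi)\,\xi^*\quad(l>j),\qquad u_l(z):=y_l\quad(l\le j).
\]
For $l>j$ we have $\|u_l(z)\|_2^2=1+(|z|^2-1)|y_l(\xi)|^2$, and $u_l(0)$ vanishes at $\xi$. Thus $\Psi(u(0))=0$, while $u(1)=y$. Apply the Schwarz lemma on a disc of radius $\sigma>1$, together with \eqref{max}. We get
\[
\log\sigma\le\frac{\sigma^2-1}2\sum_{l>j}\Delta_l\,|y_l(\xi)|^2.
\]
Letting $\sigma\to1$ gives $1\le\sum_{l>j}\Delta_l|y_l(\xi)|^2\le\rho^2\max_{l>j}|y_l(\xi)|^2$.
\end{proof}

The second lemma is a Newton-type interpolation estimate, in the spirit of Kergin \cite{Ker}.

\begin{lem}\label{interp}
Let $\xi_1,\dots,\xi_\delta\in\C^{n+1}$ satisfy $\|\xi_i\|_\infty\le\rho$. Every $p\in R$ is congruent modulo $\fm_{\xi_1}\cdots\fm_{\xi_\delta}$ to a polynomial $\hat p$ with $\|\hat p\|_{(r^2)}\le r^{2\delta}\|p\|_{(r)}$.
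\end{lem}

\begin{proof}
Let $\|\xi\|_\infty\le\rho$. In each monomial of $p$, replace the factors by the coordinates of $\xi$ one at a time. Since $r=2\rho$, this gives
\[
p=p(\xi)+\sum_l(x_l-\xi_l)\,p_l,\qquad|p(\xi)|\le\|p\|_{(r)},\qquad\sum_l\|p_l\|_{(r)}\le\|p\|_{(r)}/\rho.
\]
Apply this to $p$ at $\xi_1$, then to the $p_l$ at $\xi_2$, and so on. Let $\hat p$ be the result of discarding the remainder after $\delta$ steps. Each linear factor has $\|\cdot\|_{(r^2)}$-norm at most $r^2+\rho=(2r+1)\rho$. So $\|\hat p\|_{(r^2)}\le\|p\|_{(r)}\sum_{i<\delta}(2r+1)^i\le r^{2\delta}\|p\|_{(r)}$.
\end{proof}

The third lemma handles the last division, and is what avoids a term of order $d^{n+1}$.

\begin{lem}\label{last}
Let $F$ be a form of degree $d$ with $\|F\|_1\le1$, not vanishing at $z_1,\dots,z_\delta\in\C^{n+1}$. Let $\fp_i$ be the ideal of the line $\C z_i$, and put $\kappa_i:=\|z_i\|_\infty^d/|F(z_i)|\ge1$. For every form $p$ of degree $\ell\ge\delta+d-1$, there is a form $Q$ of degree $\ell-d$ (possibly zero) with
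\[
p-QF\in\fp_1\cdots\fp_\delta,\qquad\|Q\|_1\le\kappa_1\cdots\kappa_\delta\,\|p\|_1\sum_{i<\delta}(4\ell)^i.
\]
\end{lem}

\begin{proof}
We use induction on $\delta$, taking $Q=0$ for $\delta=0$. Scale $z:=z_1$ so that its coordinate of some index $i$ equals $1=\|z\|_\infty$. Put $Q_0:=x_i^{\ell-d}\,p(z)/F(z)$. The form $p-Q_0F$ vanishes at $z$, and its $\|\cdot\|_1$-norm is at most $2\kappa_1\|p\|_1$.

Let $w_l:=x_l-x_l(z)\,x_i\in\fp_1$, so that $\|w_l\|_1\le2$. Replacing factors one at a time as before, we get
\[
p-Q_0F=\sum_lw_l\,p_l,\qquad\sum_l\|p_l\|_1\le2\ell\kappa_1\|p\|_1.
\]
Let $Q_l'$ be given by the induction hypothesis for $p_l$ and $z_2,\dots,z_\delta$. Then $Q:=Q_0+\sum_lw_lQ'_l$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{infinite}]
We use the basis of Lemma \ref{frame}. Let $z_1,\dots,z_{\delta_n}$ be the points of the fibre $V_n(1)$, and put $\Pi:=\prod_i\|z_i\|_\infty^d$.

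Dividing all the $F_j$ by $\Lambda$ multiplies $G$ by $\Lambda$ and divides $\nu_j$ by $\Lambda^{\delta_j}$. We make this change in Steps 1 and 2, so that $\|F_j\|_1\le1$ there.

\medskip\noindent\emph{Step 1: the series $\tau_j$.} Put
\[
B_j:=\frac{(3r)^{d^{j+1}}}{|\nu_j|}\quad(j<n),\qquad B_n:=(5Dr)^D(n+1)^{5D/8}\,\frac{\Pi}{|\nu_n|},
\]
and let $M_0:=1$ and $M_{j+1}:=M_jB_j\,r^{2d^{j+1}}$ for $j<n$. For $j<n$ we have $|\nu_j|\le\rho^{d\delta_j}$ by Lemma \ref{frame}, so $B_j\ge1$. Also $|\nu_n|\le\Pi$, so $B_n\ge r^D$.

For $j<n$, let $\Gamma_j$ be the set of $b=(b_{j+1},b')\in\C\times\C^{n-j}$ with $|b_{j+1}|=1$ and $\|b'\|_\infty\le1/r$. Let $\Gamma_n:=\{1\}$. We claim that, for all $p\in R$,
\begin{align}
|\langle\eta_j,p\rangle(b)|&\le M_j\,\|p\|_{(r)}&&\text{if }\|b\|_\infty\le1,\label{Aj}\\
|\langle\tau_j,p\rangle(b)|&\le M_jB_j\,\|p\|_{(r)}&&\text{if }b\in\Gamma_j.\label{Bj}
\end{align}
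For $j=0$, inequality \eqref{Aj} concerns the value of $p$ at a point of norm at most $\rho$, so it holds.

Assume \eqref{Aj} for some $j<n$, and let $b\in\Gamma_j$. The roots of $\cN_j(\,\cdot\,,b')$ come from points of the cone over $W_{j+1}$. By Lemma \ref{frame} they have modulus at most $\rho/r=1/2$. Hence the series $\cN_j^{-1}$ converges at $b$, and $|\cN_j(b)|\ge|\nu_j|\,2^{-d\delta_j}$.

Let $F_b^*$ be obtained from $F_{j+1}^*$ by evaluating the coefficients $a_i$ at $b$. The points of $V_j(b)$ have norm at most $\rho$, so $|a_i(b)|\le\binom{\delta_j}i\rho^{di}$. Thus
\[
\|F^*_b\|_{(r)}\le(\rho^d+r^d)^{\delta_j}\le(3r/2)^{d\delta_j}.
\]
As $\langle\tau_j,p\rangle(b)=\langle\eta_j,pF_b^*\rangle(b)/\cN_j(b)$, we obtain \eqref{Bj}.

Next, integrate over $|b_{j+1}|=1$. For $\|b'\|_\infty\le1/r$ this gives
\[
|\langle\eta_{j+1},p\rangle(b')|\le M_jB_j\,r^{e_{j+1}}\|p\|_{(r)}.
\]
If $p$ is homogeneous, then $\langle\eta_{j+1},p\rangle$ is homogeneous of degree at most $\deg p+E_{j+1}$. Rescaling and adding over homogeneous components, we get, for all $p$ and $\|b'\|_\infty\le1$,
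\[
|\langle\eta_{j+1},p\rangle(b')|\le M_jB_j\,r^{e_{j+1}+E_{j+1}}\|p\|_{(r^2)}.
\]
For generic $b'$, the left-hand side depends only on $p$ modulo $\prod_{\xi\in V_{j+1}(b')}\fm_\xi$, by Lemma \ref{tau} and \eqref{prodm}. We may therefore replace $p$ by the polynomial $\hat p$ of Lemma \ref{interp}. By \eqref{bez}, $e_{j+1}+E_{j+1}+2\delta_{j+1}\le2d^{j+1}$. This proves \eqref{Aj} for $j+1$ at generic points, and then everywhere by continuity.

It remains to prove \eqref{Bj} for $j=n$. Put $\ell:=\delta_n+d-1\le5D/4$. Apply Lemma \ref{last} to $F_{n+1}$, the points $z_i$ and the form $y_{n+1}^\ell$. We have $\|y_{n+1}\|_1\le\sqrt{n+1}$ and $\prod_i\kappa_i=\Pi/|\nu_n|$. So the resulting form $Q$, of degree less than $D$, satisfies $\|Q\|_{(r)}\le B_n$. By \eqref{prodm}, $QF_{n+1}\equiv1$ modulo $I_n+(y_{n+1}-1)$. Therefore
\[
\langle\tau_n,p\rangle(1)=\langle\tau_n,pQF_{n+1}\rangle(1)=\langle\eta_n,pQ\rangle(1),
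\]
and \eqref{Bj} follows from \eqref{Aj}.

\medskip\noindent\emph{Step 2: the polynomials $G_j$.} For a series $t$ and an integer $\ell\ge0$, let $[t]_\ell$ be the supremum of the moduli of the coefficients of those $y^\alpha$ whose negative exponents have sum at least $-\ell$. For elements of $\cK_i\otimes T^j$, we add these quantities over the components. Let $\pr:T^j\to\Omega^j$ delete the terms with $\alpha_{j+1}<0$.

In the coordinates $y$, the sum of the moduli of the coefficients of $F_i$ is at most $(n+1)^{d/2}$. Since $\omega_j=\pr\omega_j$, formula \eqref{omega} gives
\[
[\omega_j]_{jd}\le[\pr t_j]_{jd}+(n+1)^{1+d/2}\,[\omega_{j+1}]_{(j+1)d}.
\]
Hence $[G]_0\le(n+1)^{1+n+nd/2}\max_j[\pr t_j]_{jd}$.

A coefficient that enters $[\pr t_j]_{jd}$ is a coefficient of $\langle\tau_j,x_0^{D-E_j}y^\beta\rangle$ with $|\beta|\le j(d-1)$. It belongs to a monomial with $\alpha_{j+1}\ge0$, whose degree in $y_{j+2},\dots,y_{n+1}$ is therefore at most $D$. We have
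\[
\|x_0^{D-E_j}y^\beta\|_{(r)}\le r^{2D}(n+1)^{nd/2}.
\]
We now use \eqref{Bj} and Cauchy's inequalities on $\Gamma_j$. For $j<n$ these cost a factor $r^D$. For $j=n$ they cost nothing, because the series in question is a single monomial. Since $M_jB_jr^D\le M_nB_n$ for $j<n$, we get in all cases
\[
[\pr t_j]_{jd}\le M_nB_n\,r^{2D}(n+1)^{nd/2}.
\]

On the unit torus in the coordinates $x$ we have $\sum_l|y_l|\le n+1$. Hence $\sum_j|G_j|\le(n+1)^{D-d}[G]_0$.

We collect the constants. By \eqref{elem}, $M_n\le(3r^3)^{2D}/|\nu_0\cdots\nu_{n-1}|$. Also $5Dr=\frac5{16}r^3$. The total exponent of $n+1$ is
\[
1+n+nd+D-d+\tfrac58D\le(n-1)+nd+\tfrac{13}8D\le3D.
\]
Undoing the normalization of the $F_j$, we conclude that
\begin{equation}\label{Gbound}
\sum_j|G_j|\le\big(3r^{11}(n+1)^3\big)^D\,\Lambda^{\delta_0+\dots+\delta_n-1}\,\frac{\Pi}{|\nu_0\cdots\nu_n|}.
\end{equation}

\medskip\noindent\emph{Step 3: the denominator.} We have $|\Phi_0(y)|=1$ and $|\Phi_n(y)|^d\,\Pi=H(\Phi_n)^d$. So \eqref{key} gives
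\[
X:=\frac{|c|\,\Pi}{|\nu_0\cdots\nu_n|}=\frac{H(\Phi_n)^d\prod_{j=1}^{n-1}|\Phi_j(y)|^d}{|\Psi(y)|}.
\]
Put $\epsilon_j:=(n+1-j)d^j\log(n+1)$. Put $m_j:=m(\Phi_j)$ for $j<n$, and $m_n:=\log H(\Phi_n)\le m(\Phi_n)$. By \eqref{mahler}, $\log|\Phi_j(y)|\le m_j+\epsilon_j/2$ for $j<n$. By Lemma \ref{frame}, $\log|\Psi(y)|\ge\sum_j(m_j-\epsilon_j/2)$. Using Lemma \ref{heights} and \eqref{elem}, we obtain
\begin{align*}
\log X&\le(d-1)\sum_{j=1}^nm_j+\frac{d+1}2\sum_{j=1}^{n-1}\epsilon_j+\frac{\epsilon_n}2\\
&\le(d-1)\sum_{j=1}^njd^{j-1}\log\Lambda+\frac{3d}2\sum_{j=1}^{n-1}\epsilon_j+\frac{\epsilon_n}2\\
&\le(d-1)\sum_{j=1}^njd^{j-1}\log\Lambda+\frac{19}2D\log(n+1).
\end{align*}
Finally, $\delta_j\le d^j$ and
\[
\sum_{j=0}^{n-1}d^j+(d-1)\sum_{j=1}^njd^{j-1}=nD.
\]
Together with \eqref{Gbound}, this proves the proposition.
\end{proof}

\section{An optimal arithmetic Nullstellensatz}

\subsection{Proof of Theorem \ref{T1}}

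We first prove a more precise statement, in the notation of Sections 1 and 3.

\begin{thm}\label{precise}
There exist $a\in\Z\setminus\{0\}$ and $g_1,\dots,g_s\in\Z[x_1,\dots,x_n]$ with
\begin{itemize}
\item $a=g_1f_1+\dots+g_sf_s$,
\item $\deg g_i\le D-d$,
\item $|a|,\ L\,|g_i|\le2\,\Lambda^{nD+\delta_n}\,C^D$.
\end{itemize}
\end{thm}

\begin{proof}
Let $U$ be the space of $s$-tuples of polynomials in $\Q[x_1,\dots,x_n]$ of degree at most $D-d$, and let $\mathbf 1_i$ be the $i$-th unit tuple. Let $S\subset U$ be the space of Koszul relations
\begin{equation}\label{kos}
\sum_{i<l}w_{il}\,(f_i\mathbf 1_l-f_l\mathbf 1_i),\qquad\deg w_{il}\le D-2d.
\end{equation}
The tuples with integer coefficients map onto a lattice $M$ in $U/S$. The evaluation $g\mapsto\sum_ig_if_i$ factors through $U/S$.

Choose an admissible basis over $K$. Let $\gamma\in(U/S)\otimes K$ be the class of the tuple with entries
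\[
c\sum_{j=1}^{n+1}\lambda_j^{i-1}\,G_j(1,x_1,\dots,x_n)\qquad(1\le i\le s).
\]
It evaluates to $c$. Koszul relations among the $F_j$ give Koszul relations among the $f_i$. So, by Proposition \ref{indep}, after any extension of $K$ we may compute $\gamma$ from any admissible basis.

Proposition \ref{finite} now shows that the coordinates of $\gamma$ in a basis of $M$ are integral at every finite place. They therefore lie in $\cO_K=\Z[\zeta]$, and
\[
\gamma=\sum_{0\le l<q/2}\zeta^l\gamma_l,\qquad\gamma_l\in M.
\]
The evaluation of $\gamma_l$ is the coefficient of $\zeta^l$ in $c$, and it is an integer. We fix $l$ such that this integer $a$ is not zero.

The trace of $\zeta^i$ vanishes for $0<|i|<q/2$. Hence $\gamma_l$ is the average of $\sigma(\zeta^{-l}\gamma)$ over the complex embeddings $\sigma$ of $K$. By Proposition \ref{infinite}, each $\sigma(\gamma)$ has a representative with coefficients bounded by $B:=\Lambda^{nD+\delta_n-1}C^D$. Averaging and taking real parts, we get a real representative $g'$ of $\gamma_l$ with the same bound.

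Let $g''$ be an integral representative of $\gamma_l$. Then $g''-g'$ has the form \eqref{kos} with real polynomials $w_{il}$. Round their coefficients to the nearest integers, and subtract the resulting integral relation from $g''$. This gives an integral representative $g$ of $\gamma_l$ with
\[
|g_i|\le B+L/2\le2B.
\]
We have $\sum_ig_if_i=a$, and evaluation at the origin gives $|a|\le L\max_i|g_i|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The degree bound is that of Theorem \ref{precise}. For the height we use $\delta_n\le D$, $\Lambda\le2L$ and
\[
\log C\le\tfrac{11}2\,n\log d+\tfrac{25}2\log(n+1)+16.4.
\]
To obtain $(*)$, it suffices to check that
\[
\frac{\log2}D+(n+1)\log2+\log C\le6(n+1)\log(5d).
\]
We have $(\log2)/D<0.2$, $\big(6(n+1)-\frac{11}2n\big)\log d>4.8$ and $6\log5-\log2>8.9$. So this follows from
\[
11.8+12.5\log(n+1)\le8.9\,(n+1),
\]
which holds for all $n\ge2$.

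Finally, we may discard some of the $f_i$ and assume that they are linearly independent over $\Q$. Then $s\le N$ and $L\le N^2e^h$. Since $N\ge\binom{d+2}2\ge3d\ge6$, we have $5d\le N^{4/3}$. Hence $\log L+6\log(5d)\le h+10\log N$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}[Proof of (1)]
Let $P_0,\dots,P_n$ be generic forms of degree $d$. Let $S_i$ be the derivative of $\Res$ with respect to the coefficient of $x_0^{d-1}x_i$ in $P_0$.

Suppose that a specialization of the $P_j$ has a common zero $z$. Then $\Res$, as a function of $P_0$ alone, vanishes on the hyperplane $P_0(z)=0$. So $(S_0,\dots,S_n)$ is a multiple of $z$. Since $\Res$ is primitive and absolutely irreducible, it follows that
\begin{equation}\label{zero}
P_j(S_0,\dots,S_n)\equiv0\pmod{\Res}
\end{equation}
as polynomials over $\Z$. As $S_0$ is non-zero and has smaller degree than $\Res$, the set $Y:=\{\Res=S_0=0\}$ has codimension $2$. It does not contain $P^0:=(x_0^d,\dots,x_n^d)$, whose resultant is $1$.

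We can therefore choose a system $P$ with rational coefficients in $[-1,1]$ such that $\log|\Res(P)|>\log\mu(n,d)-\varepsilon$ and the line $\{P^0+tP\}$ misses $Y$. Let $b$ be a common denominator of the coefficients of $P$. The polynomials
\[
A(t):=\Res(P^0+tbP),\qquad S(t):=S_0(P^0+tbP)
\]
lie in $\Z[t]$ and have no common root. So the ideal they generate contains an integer $b'\ge1$.

Let $t$ be a large multiple of $b'$. Then $A(t)\equiv1\pmod{b'}$, so the integers $A(t)$ and $S(t)$ are coprime. Let $f_1,\dots,f_{n+1}$ be obtained from $P^0+tbP$ by setting $x_0=1$. They have no common complex zero, because $A(t)\ne0$. By \eqref{zero} they have the common zero $(S_1/S_0,\dots,S_n/S_0)$ modulo $A(t)$. So $A(t)$ divides $a$ in every B\'ezout identity.

As $t\to\infty$, the height $h$ tends to infinity, $h\le\log(tb+1)$, and
\[
\log|A(t)|=(n+1)D\log(tb)+\log|\Res(P)|+o(1).
\]
The assertion follows.
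\end{proof}

\begin{proof}[Proof of (2)]
Adding zero polynomials, we may assume $s=n+1$. Let $f^h$ be the system of homogenizations of degree $d$. Constants implied by $O(1)$ depend only on $n$ and $d$.

Suppose first that $a:=\Res(f^h)\ne0$. The generic resultant times $x_0^{(n+1)(d-1)+1}$ lies in the ideal of the generic forms over $\Z$ \cite{Jou}. By homogeneity, the cofactors can be taken of degree $(n+1)D-1$ in the coefficients of the forms. Specializing, we get a B\'ezout identity of degree at most $D$ with
\[
h(a)\le(n+1)Dh+\log\mu(n,d),\qquad h(g_i)\le((n+1)D-1)\,h+O(1).
\]

Suppose now that $\Res(f^h)=0$. Then the $F_j$ have a common zero at infinity. This forces $\delta_n<D$. Otherwise all the $e_j$ would vanish by \eqref{bez}, and the common zeros of $F_1,\dots,F_n$ would be the points of $V_n$, none of which is at infinity. Theorem \ref{precise} then gives $h(a),h(g_i)\le((n+1)D-1)\,h+O(1)$.

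In both cases the assertion follows for $h$ large.
\end{proof}

\begin{proof}[Proof of (3)]
Let $P_0,\dots,P_l$ be forms of degree $d$ in $x_0,\dots,x_l$, with independent coefficients uniformly distributed in $[-1,1]$. Let $w_l$ be the expectation of $\log|\Res(P_0,\dots,P_l)|$. Then $w_0=-1$ and $\log\mu(n,d)\ge w_n$.

For $l\ge1$, let $\varrho_i$ be the resultant of the restrictions of $P_1,\dots,P_l$ to $x_i=0$. Let $z$ run over the $d^l$ common zeros of $P_1,\dots,P_l$, normalized by $z_0=1$. Almost surely, the Poisson formula gives
\[
|\Res(P_0,\dots,P_l)|=|\varrho_0|^d\prod_z|P_0(z)|,\qquad\prod_z|z_i|=|\varrho_i/\varrho_0|.
\]
Each $\log|\varrho_i|$ has expectation $w_{l-1}$, so $\sum_z\log|z_i|$ has expectation zero.

Let $v(z)$ be the vector of the monomials of degree $d$ at $z$. By the inequality of the arithmetic and geometric means,
\[
\|v(z)\|_2\ge\binom{l+d}d^{1/2}|z_0\cdots z_l|^{d/(l+1)}.
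\]
The real part or the imaginary part of $v(z)$ has norm at least $\|v(z)\|_2/\sqrt2$.

Ball \cite{Bal} proved that every hyperplane section of the unit cube has volume at most $\sqrt2$. So the scalar product of the coefficient vector of $P_0$ with a real unit vector has density at most $1/\sqrt2$. The logarithm of its modulus therefore has expectation at least $-1-\frac12\log2$. It follows that the mean of $\log|P_0(z)|$ over $P_0$ is at least $\log\|v(z)\|_2-2$.

Altogether,
\[
w_l\ge d\,w_{l-1}+d^l\Big(\frac12\log\binom{l+d}d-2\Big),
\]
and so $w_n\ge D\sum_{l=0}^n\big(\frac12\log\binom{l+d}d-2\big)$. To conclude, pair $l$ with $n-l$ and use $\binom{l+d}d\binom{n-l+d}d\ge N$.
\end{proof}

\end{document}
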